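\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Non-uniqueness of equilibrium crystals in convex potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the minimizers, at prescribed volume, of the free energy
$$\int_{\partial^*E}\Phi(\nu_E)\,d\cH^{N-1}+\int_E g,\qquad E\subset\R^N,$$
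where $\Phi$ is a surface tension and $g$ is a convex potential. A question attributed to Almgren asks whether they are convex and unique. We prove that uniqueness up to translations fails. In every sufficiently large dimension we construct a smooth uniformly elliptic $\Phi$ and a smooth uniformly convex $g$ such that no minimizer inherits the symmetries of the energy. Non-uniqueness also occurs for an open set of surface tensions, which contains crystalline ones and ones without symmetries, and for the anisotropic isoperimetric problem inside a convex body.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the uniqueness of solutions to the problem
\begin{equation}\label{pb}
\min\Big\{\cE(E):=\int_{\partial^*E}\Phi(\nu_E)\,d\cH^{N-1}+\int_E g\ :\ E\subset\R^N,\ |E|=m\Big\},
\end{equation}
where $m>0$, the surface tension $\Phi$ is convex, positively $1$-homogeneous and positive outside the origin, and the potential $g$ is convex. The competitors are sets of finite perimeter, with reduced boundary $\partial^*E$ and outer normal $\nu_E$. The surface term is an anisotropic total variation, whose first variation is an anisotropic $1$-laplacian.

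Problem \eqref{pb} is the classical model for a crystal at equilibrium in an external field. If $g=0$, its solution is the Wulff shape, which is convex and unique up to translations. Whether these properties survive in a convex potential is a question attributed to Almgren (see \cite{McC,FM,DPG}). McCann \cite[p.~700]{McC} points out that the equilibrium crystal ``is not known to be connected, much less convex or unique'', and the question is restated with the same three parts in \cite{BNO}.

\medskip

As far as we know, all the available results on the shape and the uniqueness of minimizers are affirmative. In the plane, McCann \cite{McC} proved that the components of a minimizer are convex, and that uniqueness holds among convex sets. De Philippis and Goldman \cite{DPG} proved connectedness in every dimension for regular data and strictly convex $g$. Together, these two results give convexity and uniqueness for $N=2$; see also \cite{In}. In higher dimension, small masses are treated in \cite{FM,In} and large masses in \cite{ACC,CC} and, very recently, in \cite{LM}. For $N=3$, a criterion for convexity and uniqueness at all masses is given in \cite{IK}.

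\medskip

We answer the uniqueness question in the negative. For all large $N$ we find smooth, uniformly elliptic and uniformly convex data, invariant under a finite group of isometries, for which no minimizer is invariant (Theorem \ref{main}). Symmetry is not essential: for every $\Phi$ in a certain open set, the minimizer jumps as $g$ runs along a fixed segment of uniformly convex potentials (Theorem \ref{robust}).

\medskip

Let us outline the method. One step resembles the work of De Cicco, Giachetti, Oliva and Petitta \cite{DGOP} on $1$-Laplace equations with a singular lower order term. They link the problem to problems with superlinear growth, estimate in $BV$ a power of the unknown in place of the unknown itself, and pass to the limit through a bounded vector field $z$, as in \cite{An}. For a set $\{(x,y)\in\R^n\times\R^j:|y|<r(x)\}$, the energy in \eqref{pb} has linear growth in $\nabla r$, and its Euler--Lagrange equation contains a singular term of order $(j-1)/r$. The right power is $\rho=r^j$. Here, by contrast, the superlinear problem is the limit. As $j\to\infty$ one finds
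\begin{equation}\label{F}
\cF_{\Lambda,V}(\rho)=\int_{\R^n}\Big(\Lambda\Big(-\frac{\nabla\rho}{\rho}\Big)+V-\log\rho\Big)\rho,\qquad \int_{\R^n}\rho=1,
\end{equation}
with arbitrary convex $\Lambda$ and $V$ of quadratic growth. No theorem of \cite{DGOP} is needed for this. The appearance of logarithmic functionals in large dimension is a familiar fact (see for instance \cite{BP}).

In Section \ref{sec:block} we construct a critical point of \eqref{F} from an explicit field $z$. The Jacobian of $z$ has an eigenvalue smaller than $1/2$ at a suitable point. As a consequence, two copies of the system, interacting through a convex energy, can gain by choosing different states. In Section \ref{sec:mf} a mean field argument of Curie--Weiss type turns this gain into symmetry breaking. There the entropy is controlled by the HWI inequality of \cite{OV}, following an idea of \cite{HM}. In Section \ref{sec:limit} we return to sets. Finally, Section \ref{sec:final} deals with convex containers and with the scope of the examples.

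\section{Notation and preliminaries}

We write $\omega_j$ for the volume of the unit ball of $\R^j$. The letter $C$ denotes constants that may change from line to line and do not depend on the index of the sequence at hand. A function $V$ is \emph{$\alpha$-convex} if $V-\frac\alpha2|\cdot|^2$ is convex, and \emph{uniformly convex} if this holds for some $\alpha>0$. It is \emph{$L$-semiconcave} if $V-\frac L2|\cdot|^2$ is concave.

Let $n\ge2$. A convex function $\Lambda:\R^n\to\R$ is \emph{admissible} if, for some $A>0$,
$$A^{-1}|p|^2-A\le\Lambda(p)\le A(1+|p|^2).$$
Then its subgradients grow at most linearly, and its Legendre transform $\Lambda^*$ is admissible.

We denote by $\cP$ the set of probability densities $\rho\in W^{1,1}(\R^n)$ with finite second moment such that $\nabla\rho=-p_\rho\,\rho$ for some $p_\rho\in L^2(\rho;\R^n)$. The functional \eqref{F} is finite on $\cP$ whenever $\Lambda$ and $V$ are continuous with at most quadratic growth. For admissible $\Lambda,V$ we set
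$$I(\Lambda,V)=\inf_{\cP}\cF_{\Lambda,V}.$$

Let $W_2$ be the quadratic Wasserstein distance. By Kantorovich duality \cite{Vi}, $W_2^2(\rho,\tilde\rho)$ is the supremum of $\int u\rho+\int\tilde u\tilde\rho$ over bounded continuous functions with $u(x)+\tilde u(x')\le|x-x'|^2$.

We use the HWI inequality (\cite{OV}, \cite[Chapter 10]{AGS}) in the following form. Let $\phi$ be smooth and $\alpha$-convex, $\alpha\ge0$, with bounded Hessian, and let $H_\phi(\rho)=\int(\log\rho+\phi)\rho$. Then
\begin{equation}\label{hwi}
H_\phi(\rho)\le H_\phi(\tilde\rho)+W_2(\rho,\tilde\rho)\,\|p_\rho-\nabla\phi\|_{L^2(\rho)}-\frac\alpha2W_2^2(\rho,\tilde\rho)\qquad\forall\rho,\tilde\rho\in\cP.
\end{equation}
We also use the Euclidean logarithmic Sobolev inequality (see \cite{Ca}): for every $\eps>0$ there is $C_\eps$, independent of $n$, such that
\begin{equation}\label{lsi}
\int\rho\log\rho\le\eps\int|p_\rho|^2\rho+C_\eps n\qquad\forall\rho\in\cP.
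\end{equation}

The next three lemmas are standard. The first one expresses the gradient term through vector fields.

\begin{lemma}\label{dual}
Let $\Lambda$ be admissible and let $\sigma$ be a probability measure with finite second moment. Then
$$\sup_{z\in C^1_c(\R^n;\R^n)}\int(\Div z-\Lambda^*(z))\,d\sigma$$
is finite if and only if $\sigma$ has a density $\rho\in\cP$. In this case it equals $\int\Lambda(p_\rho)\rho$.
\end{lemma}

\begin{proof}
If the supremum is finite, the linear map $z\mapsto\int\Div z\,d\sigma$ is bounded for the norm of $L^2(\sigma)$. Hence $D\sigma=-p\,\sigma$ with $p\in L^2(\sigma)$. Thus $\sigma$ has a $BV$ density, and the same identity shows that it belongs to $\cP$. Conversely, for $\rho\in\cP$ the integral equals $\int(z\cdot p_\rho-\Lambda^*(z))\rho\le\int\Lambda(p_\rho)\rho$. Equality is approached by approximating in $L^2(\rho)$ a measurable selection of $\partial\Lambda(p_\rho)$.
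\end{proof}

\begin{lemma}\label{compact}
Let $\rho_j$ be probability densities, bounded in $BV(\R^n)$ and with bounded second moments. Then, along a subsequence, $\rho_j\to\rho$ and $\rho_j\log\rho_j\to\rho\log\rho$ in $L^1(\R^n)$. Moreover, $I(\Lambda,V)$ is attained if $\Lambda$ and $V$ are admissible.
\end{lemma}

\begin{proof}
The sequence is precompact in $L^1$ and bounded in $L^{n/(n-1)}$. For small $\eps>0$, H\"older's inequality and the moment bound show that $\rho_j^{1+\eps}+\rho_j^{1-\eps}$ is equi-integrable and tight. Since $|s\log s|\le C(s^{1+\eps}+s^{1-\eps})$, Vitali's theorem applies. By \eqref{lsi}, a minimizing sequence of $\cF_{\Lambda,V}$ satisfies the assumptions. Lower semicontinuity follows from Lemma \ref{dual} and Fatou's lemma.
\end{proof}

\begin{lemma}\label{poincare}
Let $\Lambda,V$ be admissible, with $\Lambda$ $L$-semiconcave, and let $\rho$ minimize $\cF_{\Lambda,V}$. Then $\operatorname{Var}_\rho f\le L\int|\nabla f|^2\rho$ for every bounded Lipschitz function $f$.
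\end{lemma}

\begin{proof}
We may assume that $\int f\rho=0$. For small $\theta$, the density $\rho_\theta=(1+\theta f)\rho$ lies in $\cP$, and $p_{\rho_\theta}=p_\rho-\theta\nabla f/(1+\theta f)$. By semiconcavity,
$$0\le\cF_{\Lambda,V}(\rho_\theta)+\cF_{\Lambda,V}(\rho_{-\theta})-2\cF_{\Lambda,V}(\rho)\le\theta^2\int(L|\nabla f|^2-f^2)\rho+o(\theta^2).$$
It remains to divide by $\theta^2$ and let $\theta\to0$.
\end{proof}

\section{Assumptions and main results}

\begin{defin}
A \emph{surface tension} is a convex, positively $1$-homogeneous function $\Phi$ on $\R^N$ which is positive outside the origin. It is \emph{regular} if it is smooth outside the origin and $D^2\Phi(\nu)$ is positive definite on $\nu^\perp$ for every $\nu\neq0$. A potential $g$ is \emph{regular} if it is smooth and uniformly convex.
\end{defin}

Sets are identified up to null sets. If $g$ is regular, problem \eqref{pb} has a solution by the direct method. Moreover, \emph{two distinct minimizers are never translates of each other}, because $a\mapsto\cE(E+a)$ is strictly convex.

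\begin{theorem}\label{main}
There is $N_0$ with the following property. For every $N\ge N_0$ and $m>0$ there exist a finite group $G$ of permutations of the coordinates of $\R^N$, a regular surface tension $\Phi$ and a regular potential $g$, both $G$-invariant, such that no minimizer of \eqref{pb} is $G$-invariant. In particular, \eqref{pb} has two minimizers which are not translates of each other.
\end{theorem}

The second result shows that non-uniqueness does not rely on symmetries.

\begin{theorem}\label{robust}
For every sufficiently large $N$ and every $m>0$ there exist a regular surface tension $\Phi_0$, regular potentials $g_-,g_+$ and $\eps>0$ with the following property. For every surface tension $\Phi$ with $|\Phi-\Phi_0|\le\eps\Phi_0$, there is a convex combination $g$ of $g_-$ and $g_+$ for which \eqref{pb} has two minimizers which are not translates of each other.
\end{theorem}

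\begin{remark}
For $N=2$ and regular data the minimizer is unique by \cite{McC,DPG}, so some restriction on the dimension is necessary. In Theorem \ref{robust} one may take $\Phi$ crystalline. One may also take $\Phi$ regular and invariant under no linear map other than the identity.
\end{remark}

\section{A logarithmic problem which splits}\label{sec:block}

The following notion describes the gain of energy mentioned in the introduction.

\begin{defin}\label{split}
A pair $(\Lambda,V)$ of admissible functions \emph{splits} if there exist $\rho^\pm\in\cP$ and continuous functions $\Lambda^\pm,V^\pm$ with at most quadratic growth such that
\begin{equation}\label{mid}
2\Lambda\Big(\frac{p+p'}2\Big)\le\Lambda^+(p)+\Lambda^-(p'),\qquad 2V\Big(\frac{x+x'}2\Big)\le V^+(x)+V^-(x')
\end{equation}
for all $p,p',x,x'$, and
$$\cF_{\Lambda^+,V^+}(\rho^+)+\cF_{\Lambda^-,V^-}(\rho^-)<2I(\Lambda,V).$$
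\end{defin}

The aim of this section is to prove the next statement.

\begin{proposition}\label{exsplit}
For some $n$ there is an admissible pair on $\R^n$ which splits.
\end{proposition}

\subsection{A planar vector field}

For $u\in[0,1]$ and $r\in\R$ let $R_u(r)=\sqrt{2-u^2+u^2r^2}$. We fix the numbers
$$q_*=\frac{11}{10},\qquad r_*=\sqrt{1.02},\qquad \delta=10^{-6},\qquad \ell=R_{1/10}(r_*).$$
One checks that
\begin{equation}\label{numbers}
\ell>\sqrt2+10^{-5},\qquad R_{1/9}(r_*)-\delta>\ell+10^{-5}.
\end{equation}
Define
$$T(q)=\begin{cases}\delta q&\text{if }q\le1,\\ \delta q+A(q-1)e^{-1/(q-1)}&\text{if }q>1,\end{cases}$$
where $A>0$ is determined by $T(q_*)=R_1(r_*)-\ell$. The function $T$ is smooth and convex, and $T'\ge\delta$. All derivatives of positive order of $T$ and of $Q:=T^{-1}$ are bounded. The functions
$$\psi(t,r)=\int_0^tQ+\frac{r^2}2,\qquad \psi^*(q,r)=\int_0^qT+\frac{r^2}2$$
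are uniformly convex and conjugate to each other.

Let $S$ be a smooth function with $S=0$ on $(-\infty,0]$, $S=1$ on $[1,\infty)$ and $S'>0$ on $(0,1)$. Given $\eps\in(0,10^{-5})$ and $\gamma\in[0,1]$, to be chosen in Lemma \ref{point}, let $F$ be the convex function which vanishes near $-\infty$ and satisfies
$$F'(s)=S\Big(\frac{s-\ell}\eps+\gamma\Big).$$
We set $a_u(q,r)=R_u(r)-T(uq)$ and
$$\eta(q,r)=\int_0^1F(a_u(q,r))\,\frac{du}{u^2},\qquad \lambda=\frac98\psi^*+\eta,\qquad v(t,r)=F(R_1(r)-t).$$
Observe that $v$ is convex and has a bounded Hessian.

\begin{lemma}\label{eta}
The function $\eta$ is smooth and even in $r$, and its derivatives of each order at least two are bounded. Moreover $D^2\lambda\ge\frac18D^2\psi^*$ and
\begin{equation}\label{transport}
q\,\eta_q+\Big(r-\frac1r\Big)\eta_r-\eta=v(T(q),r).
\end{equation}
\end{lemma}

\begin{proof}
As $u\to0$, $a_u\to\sqrt2$ locally uniformly, and $F$ vanishes near $\sqrt2$ by \eqref{numbers}. Hence $\eta$ is smooth. As a function of $(uq,ur)$, the integrand $F(a_u)$ has derivatives of each positive order bounded uniformly in $u$. Its derivatives of order $i\ge1$ in $(q,r)$ are therefore $O(u^i)$, and this gives the bounds on $\eta$.

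Since $(q\partial_q+(r-\frac1r)\partial_r)a_u=u\,\partial_ua_u$, an integration by parts in $u$ gives \eqref{transport}.

Finally, $F''\ge0$, $0\le F'\le1$ and $R_u$ is convex, so that
$$D^2\eta\ge-\operatorname{diag}\Big(\int_0^1T''(uq)\,du,\ 0\Big).$$
The integral vanishes for $q\le1$, and equals $(T'(q)-\delta)/q\le T'(q)$ for $q>1$. Thus $D^2\eta\ge-D^2\psi^*$.
\end{proof}

From now on the derivatives of $\eta$ are evaluated at $(q,r)=(Q(t),r)$. Consider the field
$$z(t,r)=\nabla\lambda(\nabla\psi(t,r))=\Big(\frac98t+\eta_q,\ \frac98r+\eta_r\Big).$$
Its Jacobian is
$$B=\frac98\,\mathrm{Id}+M,\qquad M=\begin{pmatrix}Q'\eta_{qq}&\eta_{qr}\\ Q'\eta_{qr}&\eta_{rr}\end{pmatrix}.$$
The matrix $B$ is invertible, being a product of two positive definite matrices. For $r>0$ we put $\Psi=\psi-\log r$, and we let $x_*=(T(q_*),r_*)$.

\begin{lemma}\label{point}
One can choose $\eps$ and $\gamma$ so that the following hold.
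\begin{itemize}
\item[(i)] Near $x_*$ the matrix $B$ has two real eigenvalues $b<b_2$, and $b(x_*)<\frac12$.
\item[(ii)] Let $e$ be a smooth unit field of eigenvectors for $b_2$. The restriction of $\Psi$ to the integral curve of $e$ through $x_*$ has a nondegenerate local minimum at $x_*$.
\end{itemize}
\end{lemma}

\begin{proof}
Differentiating \eqref{transport}, we get
\begin{equation}\label{first}
M^{T}\nabla\Psi=\nabla v-\Big(0,\frac{\eta_r}{r^2}\Big).
\end{equation}
Unless otherwise stated, all quantities below are evaluated at $x_*$, where $a_1=\ell$. Constants do not depend on $\eps$ or $\gamma$. We argue in three steps.

\medskip
{\it Choice of $\gamma$.} Let $\kappa=r_*^2/R_1+(r_*^2-1)/q_*$. Since $R_1<1.43$, we have $\kappa>1/\sqrt2$ and $\kappa R_1<1.05$. Consider the equation
\begin{equation}\label{gamma}
\kappa\,S(\gamma)=\frac{\eta_r}{r_*}=\int_0^1\frac{F'(a_u)}{R_u}\,du.
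\end{equation}
For $\frac19\le u\le\frac{10}{11}$ we have $T(uq_*)\le\delta$. By \eqref{numbers}, $a_u>\ell+\eps$ and $F'(a_u)=1$ for these $u$. Since $\sqrt2\le R_u\le R_1$, the right hand side of \eqref{gamma} lies between $\frac{79}{99R_1}$ and $\frac1{\sqrt2}$. It is continuous in $\gamma$, so for each $\eps$ equation \eqref{gamma} has a solution $\gamma$, which we fix. It satisfies
$$\frac34<S(\gamma)\le\frac1{\sqrt2\,\kappa}<1.$$
In particular $F''(\ell)\ge c/\eps$ for some $c>0$. By \eqref{first} and \eqref{gamma},
\begin{equation}\label{eigen}
M^T\nabla\Psi=\mu\nabla\Psi\ \text{ at }x_*,\qquad\text{where }\ \mu:=-\frac{S(\gamma)}{q_*}\in\Big(-1,-\frac23\Big).
\end{equation}

\medskip
{\it The eigenvalues.} We have
$$\eta_{qr}=-\int_0^1F''(a_u)\,T'(uq_*)\,\frac{ur_*}{R_u}\,du<0,\qquad 0\le\eta_{rr}\le C+\frac C\eps\,\big|\{u:|a_u-\ell|\le\eps\}\big|.$$
Thus both off-diagonal entries of $M$ are negative. It follows that $M$ has two distinct real eigenvalues, that the larger one $\mu_2$ exceeds $\eta_{rr}\ge0$, and that its eigenvector $e=(e_1,e_2)$ satisfies $e_1e_2<0$. The smaller eigenvalue is then $\mu$. So $b(x_*)<\frac98-\frac23<\frac12$, which proves (i).

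The function $u\mapsto a_u$ does not depend on $\eps$. It is analytic on $(0,\frac{10}{11})$ and on $(\frac{10}{11},1)$, and $a_{10/11}>\ell$. Hence $\{u:a_u=\ell\}$ is a null set, and $\eta_{rr}=o(1/\eps)$ as $\eps\to0$. The two components of \eqref{eigen} give
$$M_{11}-\mu=Q'\,\frac{(r_*-1/r_*)^2}{q_*^2}\,(\eta_{rr}-\mu).$$
Therefore $\mu_2=\operatorname{tr}M-\mu=o(1/\eps)$.

\medskip
{\it Choice of $\eps$.} Near $x_*$, with $\mu$ the constant in \eqref{eigen}, identity \eqref{first} gives
$$(\mu_2-\mu)\,\partial_e\Psi=Y\cdot e,\qquad Y:=\nabla(v-\mu\Psi)-\Big(0,\frac{\eta_r}{r^2}\Big).$$
By \eqref{eigen}, $Y(x_*)=0$, and so $\partial_e\Psi(x_*)=0$. We differentiate along $e$ and use $\partial_e\eta_r=(Me)_2=\mu_2e_2$. At $x_*$ we find
$$(\mu_2-\mu)\,\partial_e(\partial_e\Psi)=D^2v\,e\cdot e-\mu\,D^2\Psi\,e\cdot e-\frac{\mu_2e_2^2}{r_*^2}+\frac{2\eta_re_2^2}{r_*^3}.$$
The second and the fourth term on the right are nonnegative. Since $e_1e_2<0$,
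$$D^2v\,e\cdot e\ge F''(\ell)\Big(\frac{r_*}{R_1}e_2-e_1\Big)^2\ge\frac{c\,e_2^2}{2\eps}.$$
As $\mu_2=o(1/\eps)$, we obtain $\partial_e(\partial_e\Psi)>0$ for small $\eps$. This proves (ii).
\end{proof}

\subsection{Lifting to large dimension}

The functions above are now fixed. Let $n=1+d$, and write the points of $\R^n$ as $(t,w)\in\R\times\R^d$.

If $\varphi(t,r)$ is smooth and even in $r$, then $\varphi(t,|w|)$ is smooth. Its Hessian acts as $D^2\varphi$ on the plane spanned by $(1,0)$ and $(0,w/|w|)$, and as the scalar $\varphi_r/r=\int_0^1\varphi_{rr}(t,sr)\,ds$ on the orthogonal complement. So it inherits the upper and lower bounds of $D^2\varphi$, whatever $d$ is. We use the same symbol for a function and for its lift.

Set
$$\Lambda(p)=d\,\lambda(p/d),\qquad \phi=d\,\psi+c_d,\qquad \rho_0=e^{-\phi},\qquad Z=\nabla\Lambda(\nabla\phi),$$
where the constant $c_d$ makes $\rho_0$ a probability density. Then $Z=(z_1,z_2\,w/|w|)$ is a smooth bi-Lipschitz diffeomorphism of $\R^n$. We define a potential from this field by
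$$U=\Lambda^*(Z)-\Div Z.$$

\begin{lemma}\label{lift}
For large $d$, the function $U-\phi$ is uniformly convex and has a bounded Hessian. Moreover there is $\kappa_d>0$ such that, for every $\rho\in\cP$,
\begin{equation}\label{D}
\mathcal D(\rho):=\int(\Lambda(p_\rho)+U)\rho\ \ge\ \kappa_d\int|p_\rho-\nabla\phi|^2\rho,\qquad\text{and}\quad\mathcal D(\rho_0)=0.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Gamma=Q'\eta_{qq}+\eta_{rr}-\eta_r/r$. This function does not depend on $d$, is even in $r$, and has a bounded Hessian by Lemma \ref{eta}. We compute
$$\Lambda^*(Z)=d\Big(\frac98\psi+q\eta_q+r\eta_r-\eta\Big),\qquad \Div Z=\frac98(d+1)+\Gamma+d\,\frac{\eta_r}r.$$
By \eqref{transport}, $U-\phi=\frac d8\psi+d\,v-\Gamma$ up to a constant, and the first claim follows. An integration by parts gives
$$\mathcal D(\rho)=\int\big(\Lambda(p_\rho)-\Lambda(\nabla\phi)-\nabla\Lambda(\nabla\phi)\cdot(p_\rho-\nabla\phi)\big)\rho.$$
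Since $\Lambda$ is uniformly convex, \eqref{D} follows.
\end{proof}

\begin{lemma}\label{local}
Let $V=U-\phi$. For large $d$ there exist $\rho^\pm\in\cP$ and admissible $\Lambda^\pm$ which satisfy the first inequality in \eqref{mid} and
$$\cF_{\Lambda^+,V}(\rho^+)+\cF_{\Lambda^-,V}(\rho^-)<2\cF_{\Lambda,V}(\rho_0)=0.$$
\end{lemma}

\begin{proof}
{\it A second order expansion.} Let $f,h\in C_c^\infty(\R^n)$ with $\int f\rho_0=0$. For small $\theta$ set
$$\rho_\theta=(1+\theta f)\rho_0,\qquad \Lambda_\theta=(\Lambda^*-\theta h)^*.$$
For every $\zeta\in\R^n$ we have $\Lambda_\theta(p)+\Lambda_{-\theta}(p')\ge\zeta\cdot(p+p')-2\Lambda^*(\zeta)$. Hence $\Lambda^\pm=\Lambda_{\pm\theta}$ satisfy \eqref{mid}. The function $\Lambda_\theta(p)$ is smooth in $(\theta,p)$, and it equals $\Lambda(p)$ for $p$ outside a fixed compact set. Its Taylor expansion is
$$\Lambda_\theta(\nabla\phi+\xi)=\Lambda(\nabla\phi)+Z\cdot\xi+\theta h(Z)+\tfrac12D^2\Lambda(\nabla\phi)\big[\xi+\theta\nabla h(Z)\big]^2+O(|\theta|^3+|\xi|^3).$$
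We take $\xi=-\theta\nabla f/(1+\theta f)$, multiply by $\rho_\theta$, and add the contributions of $\theta$ and $-\theta$. Including the potential and the entropy, we obtain
$$\cF_{\Lambda_\theta,V}(\rho_\theta)+\cF_{\Lambda_{-\theta},V}(\rho_{-\theta})=2\cF_{\Lambda,V}(\rho_0)+\theta^2\mathcal Q+o(\theta^2),$$
where
$$\mathcal Q=\int\Big(D^2\Lambda(\nabla\phi)\big[\nabla f-\nabla h(Z)\big]^2+2f\,h(Z)-f^2\Big)\rho_0.$$
It suffices to find $f$ and $h$ with $\mathcal Q<0$.

\medskip
{\it Choice of the test functions.} Take smooth coordinates $(\tau,s)\in[-s_0,s_0]^2$ in the $(t,r)$-plane, centered at $x_*$, in which $e=\partial_s$. By Lemma \ref{point} we may assume that $b<\frac12$ on this square, and that $s=0$ is the only minimum point of $\Psi(0,\cdot)$ on $[-s_0,s_0]$. Since $\nabla\tau\cdot e=0$, we have $B^T\nabla\tau=b\,\nabla\tau$.

Fix $\chi\in C_c^\infty(-s_0,s_0)$ with $\chi=1$ near $0$. For $f_0\in C_c^\infty(-s_0,s_0)$, let $f$ be the lift of $f_0(\tau)\chi(s)$ and let $h=(bf)\circ Z^{-1}$. The terms containing $f_0'$ cancel in
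$$\nabla f-\nabla h(Z)=\nabla f-B^{-T}\nabla(bf)=f_0(\tau)\big(\nabla\chi-B^{-T}\nabla(b\chi)\big).$$
Moreover $|D^2\Lambda|\le C/d$. In the variables $(\tau,s)$, the measure $\rho_0\,dt\,dw$ is a constant multiple of $e^{-d\Psi}J\,d\tau\,ds$, where $J>0$ is smooth and independent of $d$. Therefore, up to a positive factor,
$$\mathcal Q\le\int f_0^2(\tau)\,\mathcal J_d(\tau)\,d\tau,\qquad \mathcal J_d(\tau):=\int_{-s_0}^{s_0}\Big(\frac Cd+(2b-1)\chi^2\Big)e^{-d\Psi}J\,ds,$$
with $C$ independent of $d$ and $f_0$.

For $\tau=0$ the weight concentrates at $s=0$ as $d\to\infty$. Hence $\mathcal J_d(0)<0$ for large $d$. For such a $d$, we take $f_0\not\equiv0$ supported in an interval on which $\mathcal J_d<0$, and subject to the single linear condition $\int f\rho_0=0$. Then $\mathcal Q<0$.
\end{proof}

\subsection{Proof of Proposition \ref{exsplit}}

We do not need to decide whether $\rho_0$ is a global minimizer, since both alternatives lead to a pair which splits.

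\begin{proof}[Proof of Proposition \ref{exsplit}]
Fix $d$ as in Lemmas \ref{lift} and \ref{local}. The relative entropy $H=H_\phi$ vanishes at $\rho_0$ and is positive elsewhere. Let
$$\beta=\inf_{\rho\in\cP,\ \rho\neq\rho_0}\frac{\mathcal D(\rho)}{H(\rho)}.$$
Since $\phi$ is uniformly convex, \eqref{hwi} with $\tilde\rho=\rho_0$ and \eqref{D} give $\beta>0$ and
\begin{equation}\label{HD}
\kappa_d\,H(\rho)^2\le W_2^2(\rho,\rho_0)\,\mathcal D(\rho).
\end{equation}

If $\beta\ge1$, then $\cF_{\Lambda,U-\phi}=\mathcal D-H\ge0$. Thus $I(\Lambda,U-\phi)=0$, and this pair splits by Lemma \ref{local}, with $V^\pm=U-\phi$.

If $\beta<1$, let $\tilde\Lambda=\Lambda/\beta$ and $\tilde V=U/\beta-\phi$. These functions are admissible, and $\tilde V$ is $\alpha$-convex for some $\alpha>0$. We have $\cF_{\tilde\Lambda,\tilde V}=\mathcal D/\beta-H$, so that $I(\tilde\Lambda,\tilde V)=0$. Fix $0<\eps'<\min\{1,\alpha\kappa_d/8\}$, and choose $\rho\ne\rho_0$ with $\mathcal D(\rho)\le(1+\eps')\beta H(\rho)$. By \eqref{HD}, $W_2^2(\rho,\rho_0)\ge\kappa_dH(\rho)/2$. Hence
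$$\cF_{\tilde\Lambda,\tilde V}(\rho)+\cF_{\tilde\Lambda,\tilde V}(\rho_0)\le\eps'H(\rho)<\frac\alpha4W_2^2(\rho,\rho_0).$$
By Kantorovich duality, the strict inequality persists with $\int u\rho+\int\tilde u\rho_0$ in place of $W_2^2$, for some bounded continuous $u,\tilde u$ with $u(x)+\tilde u(x')\le|x-x'|^2$. On the other hand,
$$2\tilde V\Big(\frac{x+x'}2\Big)\le\tilde V(x)+\tilde V(x')-\frac\alpha4|x-x'|^2.$$
So $(\tilde\Lambda,\tilde V)$ splits, with $\Lambda^\pm=\tilde\Lambda$, $V^+=\tilde V-\frac\alpha4u$, $V^-=\tilde V-\frac\alpha4\tilde u$, $\rho^+=\rho$ and $\rho^-=\rho_0$.
\end{proof}

\section{Non-uniqueness for the logarithmic problem}\label{sec:mf}

Here we prove the analogues of Theorems \ref{main} and \ref{robust} for the functional \eqref{F}.

\subsection{Symmetry breaking}

\begin{proposition}\label{break}
In some dimension there is an admissible pair $(\hat\Lambda,\hat V)$, invariant under a finite group $G$ of permutations of the coordinates, such that no minimizer of $\cF_{\hat\Lambda,\hat V}$ is $G$-invariant. Moreover $\hat\Lambda$ is semiconcave and $\hat V$ is uniformly convex.
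\end{proposition}

\begin{proof}
Let $(\Lambda,V)$ be a pair on $\R^n$ which splits, and let $I=I(\Lambda,V)$.

\medskip
{\it The coupled problem.} Write the points of $(\R^n)^k\times(\R^n)^k$ as $X=(x,x')$ or $P=(p,p')$. Let $G_k$ be the group generated by the permutations of $x_1,\dots,x_k$ and by the exchange of $x$ and $x'$. With $\pi$ ranging over the permutations of $\{1,\dots,k\}$, the functions
$$\Lambda_k(P)=\max_\pi\sum_{i=1}^k2\Lambda\Big(\frac{p_i+p'_{\pi(i)}}2\Big),\qquad V_k(X)=\max_\pi\sum_{i=1}^k2V\Big(\frac{x_i+x'_{\pi(i)}}2\Big)$$
are convex, $G_k$-invariant and bounded below by $-Ck$. At each $P$, the function $\Lambda_k$ has a subgradient $\xi$ with $|\xi|^2\le C_0(k+|P|^2)$, where $C_0$ does not depend on $k$. For $\eps>0$ put
$$\hat\Lambda_k(P)=\min_{\tilde P}\Big\{\Lambda_k(\tilde P)+\frac{C_0}{2\eps}|P-\tilde P|^2\Big\}+\eps(k+|P|^2),\qquad \hat V_k=V_k+\eps|X|^2.$$
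The bound on the subgradient gives
$$\Lambda_k+\frac\eps2|P|^2\le\hat\Lambda_k\le\Lambda_k+\eps(k+|P|^2).$$
Thus $(\hat\Lambda_k,\hat V_k)$ is admissible and $G_k$-invariant, $\hat V_k$ is uniformly convex, and $\hat\Lambda_k$ is $L$-semiconcave with $L$ independent of $k$.

We test the functional with $(\rho^+)^{\otimes k}\otimes(\rho^-)^{\otimes k}$ and use \eqref{mid}. For a small $\eps$, fixed from now on, this yields $c>0$ such that
\begin{equation}\label{upper}
I(\hat\Lambda_k,\hat V_k)\le k\big(\cF_{\Lambda^+,V^+}(\rho^+)+\cF_{\Lambda^-,V^-}(\rho^-)+C\eps\big)\le2k(I-c)\qquad\forall k.
\end{equation}

Suppose by contradiction that for every $k$ there is a $G_k$-invariant minimizer $\rho_k$. Let $X$ be a random point with law $\rho_k$, and let $P=p_{\rho_k}(X)$. By \eqref{upper} and \eqref{lsi},
\begin{equation}\label{apriori}
\Ex\big(|X|^2+|P|^2\big)\le Ck.
\end{equation}

\medskip
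{\it Concentration of the empirical measures.} All the $x_i$ and $x_i'$ have the same law $\bar\rho_k$, whose second moments are bounded by \eqref{apriori}. Lemma \ref{poincare}, applied to truncations of $|x_1|^2$, shows that its fourth moments are bounded as well. Along a subsequence, $\bar\rho_k$ converges in $W_2$ to a probability measure $\bar\rho$ with finite fourth moment.

Let $\sigma_k=\frac1k\sum\delta_{x_i}$ and $\sigma_k'=\frac1k\sum\delta_{x_i'}$. If $\varphi$ is bounded and Lipschitz, Lemma \ref{poincare} gives $\operatorname{Var}\int\varphi\,d\sigma_k\le C/k$. Hence $\sigma_k\to\bar\rho$ weakly, in probability. Also $\Ex\int|x|^4d\sigma_k\le C$. Weak convergence and $W_2$ convergence agree on sets of measures with bounded fourth moment, so $W_2^2(\sigma_k,\bar\rho)\to0$ in probability. These random variables are bounded in $L^2$. The same holds for $\sigma_k'$, and we conclude that
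\begin{equation}\label{emp}
\Ex\,W_2^2(\sigma_k,\bar\rho)+\Ex\,W_2^2(\sigma'_k,\bar\rho)\to0.
\end{equation}
The optimal coupling of two empirical measures of $k$ points is given by a permutation. So there is a random permutation $\pi$ such that
\begin{equation}\label{Delta}
\Ex\,\Delta^2=o(k),\qquad\text{where }\ \Delta^2:=\sum_i|x_i-x'_{\pi(i)}|^2.
\end{equation}

We also claim that
\begin{equation}\label{chaos}
W_2^2(\rho_k,\bar\rho^{\otimes2k})=o(k).
\end{equation}
Let $Y=(y,y')$ have law $\bar\rho^{\otimes2k}$. Its two empirical measures satisfy \eqref{emp} by the same argument. Reorder $y$ and $y'$ so as to match $x$ and $x'$ optimally, which gives $\Ex|X-Y|^2=o(k)$. Then apply one uniformly distributed permutation to both $x$ and $y$, and another one to both $x'$ and $y'$, independently of each other and of $(X,Y)$. The resulting points have laws $\rho_k$ and $\bar\rho^{\otimes2k}$, and their distance is unchanged. This proves \eqref{chaos}.

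\medskip
{\it The lower bound.} Let $z\in C^1_c(\R^n;\R^n)$. With $\pi$ as in \eqref{Delta}, Young's inequality gives
\begin{align*}
\Lambda_k(P)&\ge\sum_i\big(z(x_i)\cdot(p_i+p'_{\pi(i)})-2\Lambda^*(z(x_i))\big)\\
&\ge\sum_i\big(z(x_i)\cdot p_i+z(x'_i)\cdot p'_i-2\Lambda^*(z(x_i))\big)-C\Delta|P|.
\end{align*}
We take expectations and integrate by parts. By \eqref{apriori} and \eqref{Delta},
$$C\ge\liminf_{k\to\infty}\frac1{2k}\Ex\,\Lambda_k(P)\ge\int(\Div z-\Lambda^*(z))\,d\bar\rho,$$
where the constant on the left does not depend on $z$. By Lemma \ref{dual}, $\bar\rho\in\cP$ and the lower limit is at least $\int\Lambda(p_{\bar\rho})\bar\rho$.

Similarly, $V_k(X)\ge2\sum_iV(x_i)-C\Delta(\sqrt k+|X|)$, whence $\liminf_k\frac1{2k}\Ex\,V_k(X)\ge\int V\bar\rho$.

Finally, \eqref{hwi} with $\phi=0$, together with \eqref{apriori} and \eqref{chaos}, gives
$$\int\rho_k\log\rho_k\le2k\int\bar\rho\log\bar\rho+o(k).$$
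Adding the three estimates, we find
$$\liminf_{k\to\infty}\frac1{2k}\cF_{\hat\Lambda_k,\hat V_k}(\rho_k)\ge\cF_{\Lambda,V}(\bar\rho)\ge I,$$
which contradicts \eqref{upper}.
\end{proof}

\subsection{A jump along a segment of potentials}

\begin{proposition}\label{jump}
In some dimension there exist an admissible pair $(\Lambda,V)$, with $V$ $\alpha$-convex for some $\alpha>0$, and a bounded smooth function $\Theta$ with $\|D^2\Theta\|\le\alpha$, with the following property. If $\tau\in[-1,1]$ and $\rho$ minimizes $\cF_{\Lambda,V+\tau\Theta}$, then
\begin{equation}\label{sign}
\int\Theta\rho\neq0,\qquad\text{and}\qquad\tau\int\Theta\rho<0\quad\text{if }|\tau|=1.
\end{equation}
\end{proposition}

\begin{proof}
Let $(\hat\Lambda,\hat V)$ be the pair of Proposition \ref{break}, defined on $\R^n$, and let $\hat I=I(\hat\Lambda,\hat V)$. A minimizer exists and is not invariant, so there are two distinct minimizers $\rho^\pm$. Choose a smooth function $\vartheta$, constant outside a compact set, with $\int\vartheta\rho^\pm=\pm1$. Let $K=\sup\vartheta^2$. On $(\R^n)^k$ we set
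$$\bar\vartheta=\frac1k\sum_i\vartheta(x_i),\qquad\Lambda=\sum_i\hat\Lambda(p_i),\qquad V_0=\sum_i\hat V(x_i),$$
and
$$V=V_0-\eps k\,\bar\vartheta^2,\qquad\Theta=\eps kK\,\bar\vartheta.$$
The Hessians of $k\bar\vartheta$ and $k\bar\vartheta^2$ are bounded in operator norm, uniformly in $k$. So the requirements on $V$ and $D^2\Theta$ hold for a small $\eps>0$ independent of $k$.

We recall the tensorization inequality $\cF_{\Lambda,V_0}\ge k\hat I$ (compare \cite{Ca}). Disintegrate $\rho\in\cP$ into its marginal in $(x_1,\dots,x_{k-1})$ and the conditional densities of $x_k$. The entropy splits accordingly. The field $p$ of a conditional density is the last block of $p_\rho$, and that of the marginal is the conditional expectation of the other blocks. Jensen's inequality and induction on $k$ give the claim.

Now let $\rho$ minimize $\cF_{\Lambda,V+\tau\Theta}$. Comparing it with the better of $(\rho^+)^{\otimes k}$ and $(\rho^-)^{\otimes k}$, we get
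$$k\hat I+\eps k\int(\tau K\bar\vartheta-\bar\vartheta^2)\rho\ \le\ \cF_{\Lambda,V+\tau\Theta}(\rho)\ \le\ k\hat I-\eps k(|\tau|K+1).$$
If $|\tau|=1$, then $\bar\vartheta^2\le K$ gives $\tau K\int\bar\vartheta\rho\le-1$. If $\int\bar\vartheta\rho=0$, the same inequality gives $\operatorname{Var}_\rho\bar\vartheta\ge1$, whereas $\operatorname{Var}_\rho\bar\vartheta\le C/k$ by Lemma \ref{poincare}. Hence \eqref{sign} holds for large $k$.
\end{proof}

\section{The limit as $j\to\infty$ and the proofs of the main results}\label{sec:limit}

For $E\subset\R^n\times\R^j$ with $|E|=\omega_j$, let $E_x=\{y:(x,y)\in E\}$. We consider the probability density $\rho_E(x)=|E_x|/\omega_j$. A group acting on $\R^n$ acts trivially on the factor $\R^j$.

\begin{proposition}\label{limit}
Let $(\Lambda,V)$ be an admissible pair on $\R^n$, invariant under a finite group $G$ of linear isometries, with $V$ $\alpha$-convex. For large $j$ there exist regular $G$-invariant data $\Phi_j,g_j$ on $\R^{n+j}$, with $g_j\ge V$ and $g_j-\frac\alpha2|x|^2$ uniformly convex, such that the functionals
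$$\cE_j(E)=\frac1{\omega_j}\Big(\int_{\partial^*E}\Phi_j(\nu_E)\,d\cH^{n+j-1}+\int_Eg_j\Big)-j,\qquad|E|=\omega_j,$$
have the following properties.
\begin{itemize}
\item[(i)] $\limsup_j\,\inf\cE_j\le I(\Lambda,V)$.
\item[(ii)] If $\cE_j(E_j)\le C$ along a sequence $j\to\infty$, then along a subsequence $\rho_{E_j}\to\rho$ in $L^1$, with $\rho\in\cP$ and $\cF_{\Lambda,V}(\rho)\le\liminf_j\cE_j(E_j)$.
\end{itemize}
\end{proposition}

\begin{proof}
We first prove (i) and (ii) for the potential $V(x)$ and for the support function $\Phi_j^0$ of the convex body
$$\Big\{(z,z')\in\R^n\times\R^j:\ |z'|+\frac1j\Lambda^*(z)\le1\Big\}.$$
For $j>\Lambda^*(0)$, this is a $G$-invariant surface tension.

\medskip
{\it The upper bound.} Convolution with a Gaussian does not increase $\int\Lambda(p_\rho)\rho$, which is convex in $\rho$ by Lemma \ref{dual} and translation invariant. The other two terms of $\cF_{\Lambda,V}$ converge as the variance tends to zero. So it is enough to consider a smooth, positive and bounded $\rho\in\cP$.

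Let $r=\rho^{1/j}$ and $E=\{|y|<r(x)\}$. Then $|E|=\omega_j$ and $-j\nabla r=r\,p_\rho$. For every unit vector $\nu'\in\R^j$ we have $\Phi_j^0(-\nabla r,\nu')\le1+\frac1j\Lambda(r\,p_\rho)$. Hence
$$\cE_j(E)\le\int j\big(\rho^{1-1/j}-\rho\big)+\int\rho^{1-1/j}\Lambda\big(\rho^{1/j}p_\rho\big)+\int V\rho.$$
By the moment bound, $\rho^{1-1/j}$ is integrable for large $j$. The first integrand decreases to $-\rho\log\rho$, and the second integral converges by dominated convergence. So the right hand side tends to $\cF_{\Lambda,V}(\rho)$, and (i) follows.

\medskip
{\it The $BV$ estimate.} Let $\rho_j=\rho_{E_j}$, which belongs to $BV(\R^n)$ and has finite second moment. Let $z\in C_c^1(\R^n;\R^n)$ and $j>\sup\Lambda^*(z)$. For $\nu=(\nu_x,\nu_y)$,
$$\Phi_j^0(\nu)\ge z(x)\cdot\nu_x+\Big(1-\frac{\Lambda^*(z(x))}j\Big)|\nu_y|.$$
We integrate this over $\partial^*E_j$. By the Gauss--Green formula, the first term gives $\omega_j\int\rho_j\Div z$. For the second one we use the slicing of sets of finite perimeter (see \cite{BCF}) and the isoperimetric inequality in $\R^j$: for $\varphi\ge0$,
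$$\int_{\partial^*E_j}\varphi(x)|\nu_y|\,d\cH^{n+j-1}=\int\varphi(x)\operatorname{Per}\big((E_j)_x\big)\,dx\ge j\,\omega_j\int\varphi\,\rho_j^{1-1/j}.$$
Since $s^{1-1/j}\ge s-\frac1js\log s$, we arrive at
\begin{equation}\label{lower}
\cE_j(E_j)\ge\int\big(\Div z-\Lambda^*(z)+V\big)\rho_j-\int\Big(1-\frac{\Lambda^*(z)}j\Big)\rho_j\log\rho_j.
\end{equation}
Take the supremum over the fields with $|z|\le1$. For large $j$, the inequalities of Jensen and Sobolev give
$$|D\rho_j|(\R^n)+\int V\rho_j\le C+2\int\rho_j\log^+\rho_j\le C+C\log\big(2+|D\rho_j|(\R^n)\big).$$
So $\rho_j$ satisfies the assumptions of Lemma \ref{compact}. We pass to the limit in \eqref{lower} for each fixed $z$, and then apply Lemma \ref{dual}. This proves (ii).

\medskip
{\it Regularization.} Given $\eps_j>0$, there is a regular $G$-invariant tension with $\Phi_j^0\le\Phi_j\le(1+\eps_j)\Phi_j^0$. Indeed, it suffices to approximate $\Phi^0_j$ by a smooth support function, average over $G$, and add a small multiple of the Euclidean norm. Let $g_j$ be the sum of $\eps_j(|x|^2+|y|^2)$ and of the mollification of $V$ with a radial kernel of radius $\eps_j$. Then
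$$V\le g_j\le V+C\eps_j(1+|x|^2+|y|^2).$$
Property (ii) persists, because the energy has increased. The sets used in the upper bound have finite perimeter and finite second moment. Hence (i) persists if $\eps_j\to0$ fast enough.
\end{proof}

It is enough to prove the theorems for one value of the mass. Indeed, the dilation $E\mapsto\theta E$ maps the minimizers for $(\Phi,g,m)$ onto those for $(\Phi,\theta^{-1}g(\cdot/\theta),\theta^Nm)$.

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{limit} to the pair of Proposition \ref{break}. Suppose that $\cE_j$ has a $G$-invariant minimizer $E_j$ for infinitely many $j$. By (i) and (ii), a subsequence of $\rho_{E_j}$ converges to a $G$-invariant minimizer of $\cF_{\hat\Lambda,\hat V}$, which is impossible. So, for all large $j$, no minimizer in dimension $N=n+j$ is invariant. If $E$ is a minimizer, one of its images under $G$ is then a different minimizer.
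\end{proof}

\begin{proof}[Proof of Theorem \ref{robust}]
Apply Proposition \ref{limit}, with the trivial group, to the pair of Proposition \ref{jump}. The potentials $g_j+\tau\Theta(x)$, $|\tau|\le1$, are regular. We claim that the following holds for large $j$: if $|\Phi-\Phi_j|\le j^{-2}\Phi_j$, $|\tau|\le1$, and $E$ is a minimizer for the data $(\Phi,g_j+\tau\Theta,\omega_j)$, then $\rho_E$ satisfies \eqref{sign}.

If not, we find sets $E_j$ which violate \eqref{sign}, with parameters $\tau_j\to\tau$. On $E_j$, and on the minimizers of $\cE_j$, the surface energy is at most $Cj\omega_j$. So the change of tension alters $\cE_j$ by $O(1/j)$ on these sets. The same is true for the sets in the proof of (i), whose density $\rho_E$ is prescribed. Since $\Theta$ is bounded, that proof and (ii) show that a subsequence of $\rho_{E_j}$ converges in $L^1$ to a minimizer of $\cF_{\Lambda,V+\tau\Theta}$. The negation of \eqref{sign} is a closed condition on $(\tau,\rho)$, so this contradicts Proposition \ref{jump}.

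Fix such a $j$ and such a $\Phi$. Let $\mathcal T^\pm$ be the set of $\tau\in[-1,1]$ for which some minimizer satisfies $\pm\int_E\Theta\ge0$. These sets are closed, by the compactness of minimizers in $L^1$. They cover $[-1,1]$, and $\mp1\in\mathcal T^\pm$. Hence they have a common point $\tau$. Since no minimizer has $\int_E\Theta=0$, there are two distinct minimizers for this $\tau$. The theorem follows with $\Phi_0=\Phi_j$, $g_\pm=g_j\pm\Theta$ and $\eps=j^{-2}$.
\end{proof}

\section{An extension and final remarks}\label{sec:final}

\subsection{Crystals in a convex container}

A limiting case of \eqref{pb} is the problem
\begin{equation}\label{cont}
\min\Big\{\int_{\partial^*E}\Phi(\nu_E)\,d\cH^{N-1}\ :\ E\subset\Omega,\ |E|=m\Big\},
\end{equation}
where $\Omega$ is a bounded open convex set. It was studied in \cite{SZ,ACC} for the Euclidean perimeter and in \cite{CCMN} for anisotropic ones. Under suitable regularity assumptions, uniqueness is known when $m$ is at least the volume of the Cheeger set of $\Omega$. It does not extend to all volumes.

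\begin{theorem}
For every $N\ge N_0+1$ and $m>0$ there exist a bounded open convex set $\Omega\subset\R^N$ and a regular surface tension for which \eqref{cont} has two minimizers which are not translates of each other.
\end{theorem}

\begin{proof}
Let $G,\Phi,g$ be given by Theorem \ref{main} in $\R^{N-1}$, normalized so that $g\ge0$, and let $\mathcal I$ be the minimum in \eqref{pb}. Set
$$\Omega_\eps=\{(x,s):0<s<1-\eps g(x)\},\qquad\Phi_\eps^0(\nu)=\Phi(\nu_x)+\frac1{2\eps}|\nu_s|.$$
Take a regular $G$-invariant tension with $\Phi^0_\eps\le\Phi_\eps\le(1+\eps^2)\Phi_\eps^0$, and let $\mathcal I_\eps$ be the corresponding minimum in \eqref{cont}.

Let $E\subset\R^{N-1}$ be a bounded set of finite perimeter and volume $m$. The set $\{x\in\theta_\eps E,\ 0<s<1-\eps g(x)\}$ has volume $m$ for a suitable $\theta_\eps\to1$, and its energy is at most $m/\eps+\cE(E)+o(1)$. By truncation and dilation, bounded sets approach the value $\mathcal I$. Therefore $\limsup_{\eps\to0}(\mathcal I_\eps-m/\eps)\le\mathcal I$.

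Let $E_\eps$ be a minimizer of \eqref{cont}, and let $\rho_\eps(x)\in[0,1]$ be the length of its slice over $x$. Testing with fields $z(x)$ with values in the Wulff shape of $\Phi$, and slicing as before, we get
$$\mathcal I_\eps-\frac m\eps\ge\int\Phi(-D\rho_\eps)+\frac1\eps\int_{\{\rho_\eps>0\}}(1-\rho_\eps).$$
The last term dominates both $\int g\rho_\eps$ and $\frac1\eps\int\rho_\eps(1-\rho_\eps)$. So, along a subsequence, $\rho_\eps$ converges in $L^1$ to the characteristic function of a minimizer of \eqref{pb}. It follows that, for small $\eps$, no minimizer of \eqref{cont} is $G$-invariant.

Suppose that all the images of $E_\eps$ under $G$ were translates of $E_\eps$, and let $a$ be the average of the translation vectors. By convexity, $E_\eps+a\subset\Omega_\eps$. This set is a minimizer, its barycenter is fixed by $G$, and its images under $G$ are translates of it. So it is $G$-invariant, a contradiction.
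\end{proof}

\subsection{Scope of the examples}

The dimension $N_0$ comes from compactness arguments, and we have no explicit bound for it. In particular, the examples say nothing about $N=3$. The tensions are anisotropic, and we do not claim that they are even.

Uniqueness is understood here up to translations, as in Wulff's theorem and in \cite{McC}. In \cite{IK} minimizers are also identified when they correspond under an affine map that preserves their energy. The two minimizers of Theorem \ref{main} are congruent, and we have not examined whether those of Theorem \ref{robust} can be affinely equivalent.

Finally, for regular data our minimizers are connected by \cite{DPG}, but we do not know whether they are convex. The convexity part of Almgren's question is not decided here.

\end{document}
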